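\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\co}{\mathrm{c}_{\mathrm o}^*}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Damped arithmetic means and Lipschitz functions]{Damped Arithmetic Means and Lipschitz Functions in Operator Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

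\begin{abstract}
For every operator ideal $I$ we determine the ideal generated by the differences $f(A)-f(B)$, where $f$ is Lipschitz and $A,B$ are bounded selfadjoint operators with $A-B\in I$. The answer is expressed through a damped form of the arithmetic mean. For finite rank perturbations it is the Lorentz ideal $\cL_{1,2}$. For trace class perturbations, the case of Krein's problem, it is strictly smaller than the weak trace class given by the solution of the Nazarov--Peller conjecture: for instance, $\sum s_n(f(A)-f(B))/\log(n+1)$ always converges. We also characterize the ideals that are preserved by all Lipschitz functions. The main step is a sharp endpoint inequality, proved by means of a matrix entropy.
\end{abstract}

\maketitle

\section{\bf Introduction}\label{S:1}

Calkin's correspondence \cite{Ca} describes the two-sided ideals of $B(H)$ by sets of sequences. Arithmetic means are what makes this description effective for commutators: by \cite{DFWW} they determine the commutator space of every ideal, normed or not. This led Kaftal and Weiss to a systematic study of the operation $I\to I_a$ and of its iterates (see \cite{KW1}, \cite{KW2}). In this paper we obtain a solution of the same generality for a basic problem of perturbation theory.

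Given an ideal $I$, let $I_{\Lip}$ be the ideal generated by the operators $f(A)-f(B)$, where $f$ is a Lipschitz function and $A,B\in B(H)$ are selfadjoint with $A-B\in I$. Krein \cite{Kr64} asked whether $I_{\Lip}=I$ for the trace class $\cL_1$, and Farforovskaya \cite{Fa} showed that this fails. Potapov and Sukochev \cite{PS} proved that it holds for the Schatten ideals $\cL_p$, $1<p<\infty$ (see \cite{KPSS} for other normed ideals). Nazarov and Peller \cite{NP} proved that $F_{\Lip}\subset\cL_{1,\infty}$ for the finite rank ideal $F$. Their conjecture that $(\cL_1)_{\Lip}\subset\cL_{1,\infty}$ was proved by Caspers, Potapov, Sukochev and Zanin \cite{CPSZ}. From it Sukochev, Tulenov and Zanin \cite{STZ} derived upper bounds for other ideals in terms of the Calder\'on operator $\xi\to\xi_a+\langle\sum_{k>n}\xi_k/k\rangle$.

The weak type inequality of \cite{CPSZ} is optimal among inequalities that are uniform in the size of the spectra. This does not tell us which operators actually occur as $f(A)-f(B)$. We consider three questions.
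\begin{itemize}
\item[(i)] Are $F_{\Lip}$ and $(\cL_1)_{\Lip}$ equal to $\cL_{1,\infty}$, the common arithmetic mean of $F$ and $\cL_1$?
\item[(ii)] What is $I_{\Lip}$ for an arbitrary ideal $I$?
\item[(iii)] For which ideals is $I_{\Lip}=I$?
\end{itemize}

The answer to (i) is negative in both cases. If $A,B$ have their spectra in $[0,1]$ and $\xi=s(A-B)$, then (Theorem \ref{T:endpoint})
\begin{equation}\label{e:intro}
\Big(\sum_n n\,s_n\big(f(A)-f(B)\big)^2\Big)^{1/2}\le C\|f\|_{\Lip}\sum_k\xi_k\Big(\log\frac e{\xi_k}\Big)^{1/2}.
\end{equation}
Neither side can be improved. The Lorentz ideal $\cL_{1,2}$ defined by the left side is contained in every $I_{\Lip}$, and it equals $I_{\Lip}$ exactly when the right side is finite throughout $I$ (Corollary \ref{C:small}).

Question (ii) is answered by our main result, Theorem \ref{T:main}:
\[
I_{\Lip}=I_d+I_c\qquad\text{for every ideal } I.
\]
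Here $I_d$ is generated by the \emph{damped arithmetic means}
\[
2^{-j}\sum_{k\le 2^j}\theta_{kj}\xi_k,\qquad 0\le\theta_{kj}\le1,\qquad \sum_j\theta_{kj}^2\le\log\frac e{\xi_k},
\]
of the s-number sequences of contractions in $I$. Thus each term $\xi_k$ has a finite allowance, which it may distribute over the dyadic scales in any way. The ideal $I_c$ is generated by the \emph{capped tails} $\langle\sum_{j\ge0}\min(\xi_{2^jn},2^{-j})\rangle$.

For the trace class the theorem gives $\sum s_n(f(A)-f(B))/\log(n+1)<\infty$, and for regularly decreasing sequences there is no other restriction. For example, the rate $1/(n(\log\log n)^q)$ can be reached if and only if $q>1$ (Corollary \ref{C:trace}). Although one damped mean can be much smaller than the arithmetic mean, three successive ones dominate it. This answers (iii): $I_{\Lip}=I$ if and only if $I=I_a=I_c$ (Corollary \ref{C:stable}).

The one deep result we use is the inequality of \cite{CPSZ}. Several ideas also come from earlier work. Splitting an operator into a part of small rank and a part of small Hilbert--Schmidt norm is the method of \cite{NP}. The numbers $b_Q$ of Section \ref{S:4} are a variant of Dorronsoro's \cite{Do}. The resolvents in Lemma \ref{L:key} take the place of Cuculescu's projections \cite{Cu}. The rounding of spectra in Proposition \ref{P:upper} is in the spirit of \cite[\S11]{AP}, and Example \ref{E:rankone} uses the complex Riesz products of Salem and Zygmund \cite{SZ}. The finite rank case is related to rational approximation, and there the bound $s_n=o(1/n)$ already follows from Popov's theorem \cite{Po}. The spaces $L\log^{1/2}L$ and $L^{1,2}$ occur in commutative endpoint estimates in \cite{TW} and \cite{ST}. The main new ingredient is Lemma \ref{L:key}, which controls a matrix valued spectral measure by its entropy with constants independent of the dimension.

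\section{\bf Preliminaries and notation}\label{S:2}

$H$ is a separable infinite-dimensional complex Hilbert space. All operators are bounded, and ideals are two-sided, nonzero and proper. Lipschitz functions may be complex valued. We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$.

Let $\co$ be the cone of sequences decreasing to $0$. The characteristic set $\Sigma(I)=\{s(T)\mid T\in I\}$ is a hereditary subcone of $\co$, invariant under the ampliations $D_m$, which repeat each entry $m$ times. Hence $\eta\in\co$ belongs to $\Sigma(I)$ as soon as $\eta_{2^{j+r}}=O(\xi_{2^j})$ for some $r$ and some $\xi\in\Sigma(I)$. We put $(\xi_a)_n=\frac1n\sum_1^n\xi_k$, and $I_a$ is the ideal generated by the $\xi_a$ with $\xi\in\Sigma(I)$. The principal ideal generated by $\xi$ is $(\xi)$. The ideals $\cL_{1,\infty}$ and $\cL_{1,2}$ are given by the quasinorms
\[
\|T\|_{1,\infty}=\sup_n ns_n(T),\qquad \|T\|_{1,2}=\Big(\sum_{j\ge0}\big(2^js_{2^j}(T)\big)^2\Big)^{1/2}\asymp\Big(\sum_nns_n(T)^2\Big)^{1/2}.
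\]
We use freely the inequalities $s_{m+n-1}(S+T)\le s_m(S)+s_n(T)$ and $s_{m+n-1}(ST)\le s_m(S)s_n(T)$.

By translating spectra into disjoint intervals and taking finite direct sums, one sees that each sequence in $\Sigma(I_{\Lip})$ is dominated by a single sequence $s(f(A)-f(B))$ with $A-B\in I$. Elements of $I_{\Lip}$ are most easily produced from commutators.

\begin{lemma}\label{L:cayley}
If $G=G^*$, $X=-X^*$, $[G,X]\in I$ and $f$ is Lipschitz, then $[f(G),X]\in I_{\Lip}$.
\end{lemma}
\begin{proof}
The operator $U=(1+X)(1-X)^{-1}$ is unitary, and for every $T$ we have $T-UTU^*=2(1-X)^{-1}[T,X](1-X)^{-1}U^*$. Take $A=G$ and $B=UGU^*$.
\end{proof}

For selfadjoint $A,B$ and a bounded Borel function $k$ on $\mathbb R^2$, let $T_k=T_k^{A,B}$ be the function $k$ of the commuting operators $V\to AV$ and $V\to VB$ on the Hilbert space $\cL_2$. Put $f^{[1]}(x,y)=\frac{f(x)-f(y)}{x-y}$, with value $0$ for $x=y$. If $f$ is Lipschitz and $A-B\in\cL_2$, then $f(A)-f(B)=T_{f^{[1]}}(A-B)$ (see \cite{BS}). The theorem of \cite{CPSZ} states that
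\begin{equation}\label{e:weak}
\|T^{A,B}_{f^{[1]}}(V)\|_{1,\infty}\lesssim\|f\|_{\Lip}\|V\|_1\qquad(V\in\cL_1).
\end{equation}
(For this form, apply \cite[Theorem 1.2]{CSZ} with $d=1$ to $A\oplus B$.)

We also need Krein's formula for rank one perturbations \cite{Kr53}. If $A=B+t\langle\cdot,v\rangle v$ with $\|v\|=1$, and $\Phi(z)=1+t\langle(B-z)^{-1}v,v\rangle$, then $\log\Phi(z)=\int\frac{\zeta(x)}{x-z}dx$ for $\operatorname{Im}z>0$. Here $\zeta$ is real, $|\zeta|\le1$, $\int|\zeta|=|t|$, and $\zeta$ vanishes off the convex hull of the two spectra. The resolvent difference has rank one, and
\begin{equation}\label{e:krein}
\|(A-z)^{-1}-(B-z)^{-1}\|_1=\frac{|t|\,\|(B-z)^{-1}v\|^2}{|\Phi(z)|}=\frac{|\sin\arg\Phi(z)|}{\operatorname{Im}z}\le\int\frac{|\zeta(x)|}{|x-z|^2}\,dx.
\end{equation}

Finally, we write $T\in\cK(x,y)$ if $T=T'+T''$ with $\|T'\|_{1,\infty}\lesssim x$ and $\|T''\|_1\lesssim y$.

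\begin{lemma}\label{L:K}
\textup{(i)} The relation $T\in\cK(x,y)$ passes to norm limits. It holds whenever $s_{2n-1}(T)\le s_n(T_1)+s_n(T_2)$ for all $n$, with $T_1,T_2\in\cK(x,y)$.

\textup{(ii)} If $T_i\in\cK(x,y)$ for all $i\ge1$, then $\sum i^{-4}T_i\in\cK(x,y)$.

\textup{(iii)} If $\rank T_k\lesssim2^kM$ and $\|T_k\|_2^2\lesssim\lambda^22^{-k}M$ for $k$ in a finite subset of $\mathbb Z$, then $\sum T_k\in\cK(\lambda M,0)$.

\textup{(iv)} If $T\in\cK(x,y)$, then the $N$th term of the decreasing rearrangement of $\langle2^js_{2^j}(T)\rangle$ is $\lesssim x+y/N$.
\end{lemma}
\begin{proof}
(i) We have $s_n(T'+T'')\le\frac2n\|T'\|_{1,\infty}+s_{\lceil n/2\rceil}(T'')$. Conversely, a splitting of $s(T)$ gives a splitting of the Schmidt series. So $T\in\cK(x,y)$ means that $\sum_n(s_n(T)-Cx/n)_+\lesssim y$ for an absolute $C$, and both claims follow.

(ii) Use $s_n(\sum S_i)\le\sum s_{\lceil n/2i^2\rceil}(S_i)\le\frac2n\sum i^2\|S_i\|_{1,\infty}$.

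(iii) Given $n$, choose $k_0$ with $2^{k_0}M\asymp n$ such that $\sum_{k\le k_0}T_k$ has rank at most $n/2$. The remaining sum has Hilbert--Schmidt norm $\lesssim\lambda Mn^{-1/2}$, so its $\lceil n/2\rceil$th s-number is $\lesssim\lambda M/n$.

(iv) Use the inequality in the proof of (i) and $\sum_j2^js_{\lceil2^{j-1}\rceil}(T'')\lesssim\|T''\|_1$.
\end{proof}

\section{\bf Damped arithmetic means}\label{S:3}

For $\xi\in\co$ with $\xi_1\le1$ we put
\[
\ell_k=\log(e/\xi_k),\qquad M_p=\sum_{k\le p}\xi_k\ell_k^{1/2}.
\]
Indices with $\xi_k=0$ are omitted throughout.

\begin{definition}
Let $\xi\in\co$ with $\xi_1\le1$. A damping for $\xi$ is an array $\theta_{kj}\in[0,1]$ \textup{(}$k\ge1$, $j\ge0$\textup{)} such that $\sum_j\theta_{kj}^2\le\ell_k$ for all $k$. The damped mean $\xi_\theta$ and the capped tail $\xi_c$ are
\[
(\xi_\theta)_n=\sup_{2^j\ge n}2^{-j}\sum_{k\le2^j}\theta_{kj}\xi_k,\qquad
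(\xi_c)_n=\sum_{j\ge0}\min(\xi_{2^jn},2^{-j}).
\]
The ideals $I_d$ and $I_c$ are generated, respectively, by all the $\xi_\theta$ and all the $\xi_c$ with $\xi\in\Sigma(I)$, $\xi_1\le1$.
\end{definition}

Both sequences belong to $\co$, and $\xi_\theta\le\xi_a$, $\xi\le\xi_c$. Moreover,
\begin{equation}\label{e:inf}
\inf_{L\ge0}\Big(\sum_{j<L}\xi_{2^jn}+2^{-L}\Big)\le(\xi_c)_n.
\end{equation}
To see this, take the first $L$ with $2^{-L}\le\xi_{2^Ln}$, or let $L\to\infty$ if there is none.

Domination by a damped mean can be tested without finding the damping. The following is a form of the $K$-divisibility principle of interpolation theory, with the additional constraint $k\le2^j$.

\begin{proposition}\label{P:test}
Let $\gamma_j\ge0$ for $j\ge0$, and put $u_p(j)=\big(\gamma_j-\sum_{p<k\le2^j}\xi_k\big)_+$.

\textup{(i)} If $\gamma_j\le\sum_{k\le2^j}\theta_{kj}\xi_k$ for a damping $\theta$ and all $j$, then $\|u_p\|_2\le M_p$ for all $p\ge0$.

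\textup{(ii)} If $\|u_p\|_2\le M_p$ for all $p\ge0$, then $\gamma_j\le4\sum_{k\le2^j}\theta_{kj}\xi_k$ for a damping $\theta$ and all $j$.
\end{proposition}
\begin{proof}
(i) is Minkowski's inequality.

(ii) The dampings form a convex set which is compact in the product topology. By the Hahn--Banach theorem it suffices to find, for each finitely supported sequence $\phi\ge0$, a damping with
\begin{equation}\label{e:dual}
\langle\gamma,\phi\rangle\le4\sum_k\xi_k\langle\theta_k,\phi_k\rangle,\qquad\text{where }\phi_k=\phi1_{\{2^j\ge k\}},\quad\theta_k=\langle\theta_{kj}\rangle_j.
\end{equation}
Let $t_k$ be the infimum of the $t>0$ with $\|\min(\phi_k/t,1)\|_2^2\le\ell_k$. Put $\psi_k=\min(\phi_k,t_k)$ and $\theta_k=\min(\phi_k/t_k,1)$, the latter being the indicator of the support of $\phi_k$ when $t_k=0$. Then $\theta$ is a damping, and $\|\theta_k\|_2^2=\ell_k$ when $t_k>0$. Hence
\[
\langle\theta_k,\phi_k\rangle=\|\phi_k-\psi_k\|_1+\ell_k^{1/2}\|\psi_k\|_2.
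\]
Since $\phi_k$ decreases and $\ell_k$ increases with $k$, both $t_k$ and $\psi_k$ decrease.

Now $u_0=0$, $0\le u_k-u_{k-1}\le\xi_k1_{\{2^j\ge k\}}$, and $u_k(j)=\gamma_j$ for $k\ge2^j$. Therefore
\[
\langle\gamma,\phi\rangle=\sum_k\langle u_k-u_{k-1},\phi_k\rangle\le\sum_k\xi_k\|\phi_k-\psi_k\|_1+\sum_k\langle u_k-u_{k-1},\psi_k\rangle.
\]
The $k$ with $2^{i-1}<\|\psi_k\|_2\le2^i$ form a finite interval. If it is nonempty and ends at $p_i$, then replacing each $\psi_k$ by the first one in the interval shows that it contributes at most $2^i\|u_{p_i}\|_2\le2^iM_{p_i}$ to the last sum. Finally,
\[
\sum_i2^iM_{p_i}=\sum_k\xi_k\ell_k^{1/2}\sum_{i:\,p_i\ge k}2^i\le4\sum_k\xi_k\ell_k^{1/2}\|\psi_k\|_2,
\]
which gives \eqref{e:dual}.
\end{proof}

\begin{proposition}\label{P:three}
$I_d\subset I_a\subset((I_d)_d)_d$ for every ideal $I$.
\end{proposition}
\begin{proof}
The first inclusion is clear. Let $\kappa_j=(j+1)^{-2/3}$ for $j\ge0$. Then $\sum\kappa_j^2\le4$, and
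\[
(\kappa*\kappa*\kappa)_j\ge\tfrac12(j+1)(j+2)(j+1)^{-2}\ge\tfrac12.
\]
Put $\theta_{kj}=\frac12\kappa_{j-i}$ if $i=\lceil\log_2k\rceil\le j$, and $\theta_{kj}=0$ otherwise. This is a damping for every $\xi$. With $\tilde\xi_j=2^j\xi_{2^j}$ we have $\widetilde{\xi_\theta}\ge\frac14\kappa*\tilde\xi$. So the third iterate $\eta$ satisfies $\tilde\eta_j\gtrsim\sum_{i\le j}\tilde\xi_i\ge2^j(\xi_a)_{2^j}$.
\end{proof}

\section{\bf An endpoint inequality}\label{S:4}

In the lemmas of this section $\|f\|_{\Lip}\le1$ and $f(0)=0$. We use the two dyadic grids $\{2^{-j}([0,1)+m+(-1)^jt)\mid j\ge0,\ m\in\mathbb Z\}$, $t=0,\frac13$. For each $j$, every point lies in an interval of length $2^{-j}$ of one of the grids, at distance at least $2^{-j}/6$ from its ends. Let $\cD$ consist of the unit intervals of the two grids that meet $[-1,2]$ and of all their dyadic subintervals. Thus $\cD$ is the union of at most eight dyadic trees, all inside $[-2,3]$. For $Q\in\cD$ put
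\[
\|\alpha\|_Q=\sup_Q|\alpha|+\sup_{x\ne y\in Q}|\alpha(x)-\alpha(y)|\Big(\frac{|Q|}{|x-y|}\Big)^{1/4},\qquad b_Q=\frac{\|f-L_Q\|_Q}{|Q|},
\]
where $L_Q$ is the affine function that agrees with $f$ at the ends of $Q$. Clearly $b_Q\le3$. We say that $\alpha$ is \emph{adapted} to $Q$ if it vanishes off $Q$ and $\|\alpha\|_Q\le1$.

\begin{lemma}\label{L:kernel}
\textup{(i)} $\sum_{Q\subset\Delta}b_Q^2|Q|\lesssim|\Delta|$ for every interval $\Delta$.

\textup{(ii)} Off the diagonal of $[-1,2]^2$ we have, for every $n$,
\[
f^{[1]}=k_*+\sum_{|Q|>2^{-n}}k_Q+\rho_n,\qquad k_Q(x,y)=Cb_Q\sum_{i\ge1}i^{-4}\alpha_{Q,i}(x)\beta_{Q,i}(y).
\]
Here $C$ is absolute and $\alpha_{Q,i},\beta_{Q,i}$ are adapted to $Q$. The function $\rho_n$ is bounded by $2$ and vanishes for $|x-y|>2^{-n}$, and $k_*=\sum\alpha_i(x)\beta_i(y)$ with $\sum\|\alpha_i\|_\infty\|\beta_i\|_\infty\lesssim1$.
\end{lemma}
\begin{proof}
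(i) Work in one grid. Let $a_P$ be the coefficients of $f'$ with respect to the Haar functions with values $\pm1$, so that $\sum_{P\subset\Delta}|a_P|^2|P|\le|\Delta|$. Integrating the Haar expansion on $Q$ expresses $f-L_Q$ as a sum of tent functions. The tents with $|P|=2^{-r}|Q|$ have disjoint supports, and together they contribute $\lesssim2^{-3r/4}\max|a_P|$ to $b_Q$. By the Cauchy--Schwarz inequality,
\[
b_Q^2|Q|\lesssim\sum_{r\ge0}2^{-r/4}\sum_{P\subset Q,\ |P|=2^{-r}|Q|}|a_P|^2|P|.
\]
Now sum over $Q$.

(ii) Choose smooth even functions $\varphi\ge0$ and $0\le\chi\le1$, supported in $[-\frac1{40},\frac1{40}]$, with $\int\varphi=1$ and $\chi=1$ near $0$. Put
\[
f_j=f*2^j\varphi(2^j\cdot),\qquad\chi_j=\chi(2^j(x-y)),\qquad\rho_j=\chi_j\,(f-f_j)^{[1]}.
\]
For each $j$ take a smooth partition of unity $\eta_Q$, $|Q|=2^{-j}$, on $[-1,2]$. We may assume that $\eta_Q$ is supported in $Q$ at distance at least $|Q|/10$ from its ends, and that its $r$th derivative is $O_r(|Q|^{-r})$. Let $k_*=f^{[1]}-\rho_0$ and
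\[
k_Q=\eta_Q(x)(\rho_j-\rho_{j+1})=\eta_Q(x)\big[(\chi_j-\chi_{j+1})(f-f_j)^{[1]}+\chi_{j+1}(f_{j+1}-f_j)^{[1]}\big].
\]
The required sum telescopes. The kernel $k_Q$ depends only on $f|_Q$ and does not change if $f$ is replaced by $f-L_Q$. Rescale $Q$ to $[0,1)$ and let $g$ correspond to $(f-L_Q)/|Q|$. Then
\[
k_Q=(g(x)-g(y))u_1(x,y)+b_Qu_2(x,y),
\]
where $u_1,u_2$ are smooth, are compactly supported in the open unit square, and have derivatives of each order bounded by absolute constants. Expanding $u_1,u_2$ in double Fourier series and enumerating the terms gives the stated form. The same argument on a larger square applies to $k_*=(1-\chi_0)f^{[1]}+\chi_0f_0^{[1]}$.
\end{proof}

Put $d(x,Q)=1+\dist(x,Q)/|Q|$. The exponent $\frac12$ in \eqref{e:intro} comes from the following square function.

\begin{lemma}\label{L:weights}
There are a function $S$ on $[-2,3]$ and numbers $1\le w_Q\le\inf_QS$ such that

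\textup{(i)} $w_Q\le w_P\le\frac32w_Q$ whenever $P$ is a half of $Q$;

\textup{(ii)} $\sum_Qb_Q^2w_Q^{-1}d(x,Q)^{-2}\lesssim S(x)$;

\textup{(iii)} $\int_{-2}^3S\phi\lesssim h(\log\frac eh)^{1/2}$ whenever $0\le\phi\le1$ and $\int\phi\le h\le1$.
\end{lemma}
\begin{proof}
With a large absolute constant $C_1$, put
\[
U_j(x)=C_1+\sum_{|Q|\ge2^{-j}}b_Q^2\,d(x,Q)^{-3/2},\qquad S=\lim_jU_j^{1/2},\qquad w_Q=\inf_QU_j^{1/2}\quad(|Q|=2^{-j}).
\]
The increment $U_j-U_{j-1}$ is $\lesssim1$ and has Lipschitz constant $\lesssim2^j$. Hence $U_j$ also has Lipschitz constant $\lesssim2^j$.

(i) It follows that $0\le w_P^2-w_Q^2\lesssim1$, independently of $C_1$. This gives (i) when $C_1$ is large.

(ii) It also follows that $U_j(x)\lesssim w_Q^2d(x,Q)$ for $|Q|=2^{-j}$. So the sum in (ii) is
\[
\lesssim\sum_j(U_j(x)-U_{j-1}(x))U_j(x)^{-1/2}\le2S(x).
\]

(iii) Let $\Delta$ be an interval with $2^{-j-1}<|\Delta|\le2^{-j}\le1$. The oscillation of $U_j$ on $\Delta$ is $\lesssim1$. Also $\int_\Delta(S^2-U_j)\lesssim|\Delta|$: the $Q\subset7\Delta$ are handled by Lemma \ref{L:kernel}(i), and the other $Q$ of length $2^{-i}$, $i>j$, contribute $\lesssim2^{(j-i)/2}$ at each point of $\Delta$. Thus $S^2$ has mean oscillation $\lesssim1$ on such intervals and integral $\lesssim1$ on unit intervals. By the John--Nirenberg inequality, $|\{x\in[-2,3]\mid S>t\}|\le Ce^{-ct^2}$. Therefore $\int S\phi\le\int_0^\infty\min(h,Ce^{-ct^2})\,dt$, which gives (iii).
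\end{proof}

For the next two lemmas fix one of the trees in $\cD$, with root $Q_0$. Let $v_1,\dots,v_p\in H$ be orthonormal, let $1\ge\xi_1\ge\dots\ge\xi_p>0$, and define $R:\mathbb C^p\to H$ by $Re_k=\xi_k^{1/2}v_k$. Let
\[
M\ge M_p,\qquad \cE=\sum_{k\le p}\xi_k\ell_k,\qquad \lambda\ge0,\qquad 0\le c_Q\le\min(1,\lambda w_Q),
\]
with only finitely many $c_Q\ne0$. For a selfadjoint operator $A$ with spectral measure $E$ put
\[
R_Q=E(Q)R,\qquad\mu_Q=R_Q^*R_Q,\qquad q_Q=1_{[0,|Q|]}(\mu_Q),\qquad m_Q=\tr\min(\mu_Q,|Q|).
\]
Thus $\mu$ is a matrix valued measure, and $q_Q$ selects the directions in which its mean density on $Q$ is at most one. We use twice the inequality $\tr g(\mu)\le\sum_kg(\mu_{kk})$, valid for concave $g$.

\begin{lemma}\label{L:key}
\textup{(i)} $\sum w_Qm_Q\lesssim M$ when the sum is taken over disjoint intervals.

\textup{(ii)} If each $\alpha_Q$ is adapted to $Q$, then
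\[
\Pi:=\sum_Qc_Q\,\alpha_Q(A)R_Qq_QR_Q^*\alpha_Q(A)^*\in\cK(\lambda M,\cE).
\]
\end{lemma}
\begin{proof}
(i) We have $m_Q\le\sum_k\min((\mu_Q)_{kk},|Q|)$. For each $k$ apply Lemma \ref{L:weights}(iii) to $\phi=\sum_Q\min((\mu_Q)_{kk}/|Q|,1)1_Q$, whose integral is at most $\xi_k$.

(ii) We divide the proof into four steps.

\emph{Step 1: the entropy.} If $P,P'$ are the halves of $Q$, put $\delta_Q=\mu_P-\mu_{P'}$ and
\[
X_{Q,s}=(s+\mu_Q)^{-1/2}\delta_Q(s+\mu_Q)^{-1/2},\qquad h_Q=\int_0^{|Q|}\log\det(1+\mu_Q/s)\,ds\ge0.
\]
Since $2\mu_P=\mu_Q+\delta_Q$ and $2\mu_{P'}=\mu_Q-\delta_Q$, a change of variable gives
\[
h_Q-h_P-h_{P'}=-\frac12\int_0^{|Q|}\log\det(1-X_{Q,s}^2)\,ds\ge\frac12\int_0^{|Q|}\|X_{Q,s}\|_2^2\,ds.
\]
Also $h_{Q_0}\le\sum_k\int_0^1\log(1+\xi_k/s)\,ds\le2\cE$. Summing over the tree, we get
\begin{equation}\label{e:entropy}
\sum_Q\int_0^{|Q|}\|X_{Q,s}\|_2^2\,ds\le4\cE.
\end{equation}

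\emph{Step 2: a telescoping family.} Fix $k\in\mathbb Z$ and put $\sigma_Q=2^{-k}/w_Q$. Passing to a half multiplies $|Q|w_Q$ by at most $\frac34$. Hence $\cT_k=\{Q\mid |Q|>\sigma_Q/2\}$ is finite and contains the ancestors of its members. Put
\[
G_Q=R_Q(\sigma_Q+\mu_Q)^{-1}R_Q^*,\qquad\text{so that }0\le G_Q\le E(Q).
\]
For a half $P$ of $Q\in\cT_k$, with other half $P'$, put
\[
C_P=G_P-E(P)G_QE(P),\qquad Z_P=R_P(\sigma_Q+\mu_Q)^{-1}R_{P'}^*.
\]
Write $D=\sigma_Q+\mu_Q$. Since $\sigma_P\le\sigma_Q$, we have
\[
(\sigma_P+\mu_P)^{-1}\ge(D-\mu_{P'})^{-1}\ge D^{-1}+D^{-1}\mu_{P'}D^{-1}.
\]
Therefore $Z_PZ_P^*\le C_P\le E(P)$.

The sum $\sum\tr C_P$ telescopes, and it is at most the sum of $\tr G_P$ over the halves $P$ that are not themselves in $\cT_k$. These halves are disjoint and satisfy $\sigma_P<4|P|$. So $\tr G_P\le\sigma_P^{-1}\tr\min(\mu_P,\sigma_P)\le2^{k+2}w_Pm_P$, and by (i),
\begin{equation}\label{e:trC}
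\sum_P\tr C_P\lesssim2^kM.
\end{equation}

Let $\tilde C_P=\alpha_Q(A)C_P\alpha_Q(A)^*$, where $Q$ is the parent of $P$. On a dyadic interval $P_1\subset P$ the function $\alpha_Q$ differs from a constant of modulus at most one by at most $(|P_1|/|P|)^{1/4}$. Hence
\[
E(P_1)\tilde C_PE(P_1)\le2E(P_1)C_PE(P_1)+2(|P_1|/|P|)^{1/2}.
\]
For a fixed half $P_1$ of a member of $\cT_k$, the sum $\sum_{P\supset P_1}E(P_1)C_PE(P_1)$ telescopes to $G_{P_1}-E(P_1)G_{Q_0}E(P_1)\le1$. So $\sum_{P\supset P_1}E(P_1)\tilde C_PE(P_1)$ has norm $\lesssim1$. Since $\tilde C_P\tilde C_{P_1}=0$ for disjoint intervals, \eqref{e:trC} gives
\begin{equation}\label{e:HSC}
\Big\|\sum_P\tilde C_P\Big\|_2^2\le2\sum_{P_1}\tr\Big(\tilde C_{P_1}\sum_{P\supset P_1}E(P_1)\tilde C_PE(P_1)\Big)\lesssim2^kM.
\end{equation}

\emph{Step 3: splitting the spectral pieces.} Let $\pi=\pi_{Q,k}=q_Q1_{(\sigma_Q/2,\sigma_Q]}(\mu_Q)$, and suppose that $\pi\ne0$. Then $Q\in\cT_k$. With $D$ as above put $t=D\mu_Q^{-1}\pi$, the inverse being taken on the range of $\pi$. Then $t=\pi t$, $\|t\|\le3$, and $\|R_Pt\|^2,\|R_{P'}t\|^2\le9\sigma_Q$. From $\mu_Q=2\mu_{P'}+\delta_Q$ we get
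\[
R_P\pi=R_PD^{-1}\mu_Qt=2Z_PR_{P'}t+R_PD^{-1}\delta_Qt.
\]
The same holds with $P$ and $P'$ interchanged and $\delta_Q$ replaced by $-\delta_Q$. Add the two identities and write the result as $R_Q\pi=Y_{Q,k}+N_{Q,k}$, where $Y_{Q,k}=2Z_PR_{P'}t+2Z_{P'}R_Pt$. Then
\begin{equation}\label{e:YN}
Y_{Q,k}Y_{Q,k}^*\le72\,\sigma_Q(C_P+C_{P'}),\qquad\|N_{Q,k}\|_2^2\lesssim\int_{\sigma_Q/4}^{\sigma_Q/2}\|X_{Q,s}\|_2^2\,ds.
\end{equation}
For the second inequality, note that $R_PD^{-1/2}$ and $R_{P'}D^{-1/2}$ are contractions, so that $\|N_{Q,k}\|_2\le6\|D^{-1/2}\delta_Q\pi\|_2$. For $0<s\le\sigma_Q$ we have $D^{-1}\le(s+\mu_Q)^{-1}$ and $\pi\le2\sigma_Q(s+\mu_Q)^{-1}$, so that $\|D^{-1/2}\delta_Q\pi\|_2^2\le2\sigma_Q\|X_{Q,s}\|_2^2$. Now average over $s$.

If $\|N_{Q,k}\|_2\ge\frac12\|R_Q\pi\|_2$, we redefine $Y_{Q,k}=0$ and $N_{Q,k}=R_Q\pi$, and \eqref{e:YN} remains true. Otherwise $\|Y_{Q,k}\|_2^2\ge\frac14\|R_Q\pi\|_2^2\ge\frac18\sigma_Q\rank\pi$. Since $\rank Y_{Q,k}\le\rank\pi$, in both cases
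\begin{equation}\label{e:rankY}
\rank Y_{Q,k}\lesssim\tr(C_P+C_{P'}).
\end{equation}
When $\pi_{Q,k}=0$ we put $Y_{Q,k}=N_{Q,k}=0$.

\emph{Step 4: summation.} Since $R_Qq_QR_Q^*=\sum_kR_Q\pi_{Q,k}R_Q^*$, we have $\Pi\le2\sum_k\Pi_k+2\Pi'$, where
\[
\Pi_k=\sum_Qc_Q\alpha_Q(A)Y_{Q,k}Y_{Q,k}^*\alpha_Q(A)^*,\qquad\Pi'=\sum_{Q,k}c_Q\alpha_Q(A)N_{Q,k}N_{Q,k}^*\alpha_Q(A)^*.
\]
For fixed $Q$ the intervals of integration in \eqref{e:YN} do not overlap and lie in $(0,|Q|)$. So $\tr\Pi'\lesssim\cE$ by \eqref{e:entropy} and $c_Q\le1$. By \eqref{e:trC} and \eqref{e:rankY}, $\rank\Pi_k\lesssim2^kM$. Since $c_Q\sigma_Q\le\lambda2^{-k}$, we have $0\le\Pi_k\le72\lambda2^{-k}\sum_P\tilde C_P$. Hence $\|\Pi_k\|_2^2\lesssim\lambda^22^{-k}M$ by \eqref{e:HSC}. Parts (iii) and (i) of Lemma \ref{L:K} complete the proof.
\end{proof}

The directions of large density are controlled by the fact that the perturbation is the difference of the two operators. Subtracting the midpoint of an interval $Q$ from both $A$ and $B$ shows that
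\begin{equation}\label{e:local}
\|E_A(Q)(A-B)E_B(Q)\|\le|Q|.
\end{equation}

\begin{lemma}\label{L:small}
Let $A,B$ be selfadjoint with $A-B=R\Omega R^*$, where $\Omega$ is unitary, and let $\alpha_Q,\beta_Q$ be adapted to $Q$. Then $\sum_Qc_Q\,\alpha_Q(A)(A-B)\beta_Q(B)\in\cK(\lambda M,\cE)$.
\end{lemma}
\begin{proof}
Superscripts indicate whether an object is built from $A$ or from $B$. Write
\[
E_A(Q)(A-B)E_B(Q)=R_Q^Aq_Q^A\,\Omega\,q_Q^B(R_Q^B)^*+V_Q.
\]
The first terms contribute $\mathcal R(\bigoplus\Omega)\mathcal S^*$ to our sum, where $\mathcal R$ and $\mathcal S$ are the rows with entries $c_Q^{1/2}\alpha_Q(A)R_Q^Aq_Q^A$ and $c_Q^{1/2}\bar\beta_Q(B)R_Q^Bq_Q^B$. The $(2n-1)$th s-number of this product is at most $s_n(\mathcal R\mathcal R^*)+s_n(\mathcal S\mathcal S^*)$. By Lemmas \ref{L:key}(ii) and \ref{L:K}(i), the product is in $\cK(\lambda M,\cE)$.

Next, $V_Q=E_A(Q)V_QE_B(Q)$, $\|V_Q\|\le2|Q|$ by \eqref{e:local}, and
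\[
\rank V_Q\le\rank(1-q_Q^A)+\rank(1-q_Q^B)\le(m_Q^A+m_Q^B)/|Q|.
\]
Let $T_k$ be the sum of the $c_Q\alpha_Q(A)V_Q\beta_Q(B)$ over the $Q$ with $2^{-k-1}<|Q|w_Q\le2^{-k}$. Since $(\frac34)^3<\frac12$, these $Q$ form at most three families of disjoint intervals. Hence $\|T_k\|\lesssim\lambda2^{-k}$, and $\rank T_k\lesssim2^kM$ by Lemma \ref{L:key}(i). Now apply Lemma \ref{L:K}(iii).
\end{proof}

\begin{theorem}\label{T:endpoint}
Let $A,B$ be selfadjoint with spectra in an interval of length $r$, let $A-B$ be compact with $\xi=s(A-B)$, and let $f$ be Lipschitz. Then
\[
\|f(A)-f(B)\|_{1,2}\lesssim\|f\|_{\Lip}\sum_k\xi_k\Big(\log\frac{er}{\xi_k}\Big)^{1/2}.
\]
\end{theorem}
\begin{proof}
By scaling we may assume that the interval is $[0,1]$, that $\|f\|_{\Lip}\le1$, $f(0)=0$, and that $M=\sum\xi_k\ell_k^{1/2}$ is finite and positive. Write $A-B=\sum\varepsilon_k\xi_k\langle\cdot,v_k\rangle v_k$ with $\varepsilon_k=\pm1$ and $v_k$ orthonormal. Put
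\begin{equation}\label{e:Ap}
A_p=B+\sum_{k\le p}\varepsilon_k\xi_k\langle\cdot,v_k\rangle v_k,\qquad W=f(A)-f(B),\qquad W_p=f(A_p)-f(B).
\end{equation}
All these selfadjoint operators $A_p$ have their spectra in $[-1,2]$.

Let $\zeta_k$ be the function in \eqref{e:krein} for the pair $A_k,A_{k-1}$, and put
\[
\nu_Q=\sum_k\int|\zeta_k(x)|\,d(x,Q)^{-2}dx.
\]
Let $z$ be the midpoint of $Q$ plus $\mathrm i|Q|$. We have $A_p-B=(A_p-z)\big((B-z)^{-1}-(A_p-z)^{-1}\big)(B-z)$. Telescoping the resolvents and using \eqref{e:krein} gives the first of the inequalities
\begin{equation}\label{e:nu}
\|E_{A_p}(Q)(A_p-B)E_B(Q)\|_1\lesssim\nu_Q,\qquad\sum_Qb_Q^2\nu_Q/w_Q\lesssim M.
\end{equation}
The second follows from Lemma \ref{L:weights}(ii) and (iii). It is important that $\nu_Q$ does not depend on $p$.

Fix $p$ and $\lambda\ge0$, and insert Lemma \ref{L:kernel}(ii) into $W_p=T^{A_p,B}_{f^{[1]}}(A_p-B)$. The strip $|x-y|\le2^{-n}$ in $[-1,2]^2$ is covered by $O(2^n)$ squares $\Delta\times\Delta$ of side $O(2^{-n})$. By \eqref{e:local}, the component of $A_p-B$ on the strip has squared Hilbert--Schmidt norm $\lesssim p2^{-n}$. So the diagonal contributes nothing, and the contribution of $\rho_n$ tends to zero.

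The kernel $k_*$ contributes an operator of trace norm $\lesssim\sum_{k\le p}\xi_k$. By \eqref{e:nu}, each $k_Q$ contributes an operator of trace norm $\lesssim b_Q\nu_Q$, and we use this bound when $b_Q>\lambda w_Q$. To the remaining $Q$ we apply Lemma \ref{L:small} with $c_Q=b_Q/3$, for each tree and each $i$. By Lemma \ref{L:K}(i) and (ii),
\[
W_p\in\cK\Big(\lambda M,\ \sum_{k\le p}\xi_k\ell_k+\sum_{b_Q>\lambda w_Q}b_Q\nu_Q\Big).
\]
By \eqref{e:weak}, $W-W_p\in\cK(\sum_{k>p}\xi_k,0)$.

Let $\gamma^*$ be the decreasing rearrangement of $\langle2^js_{2^j}(W)\rangle$. Given $N\ge1$, let $p$ be the number of $k$ with $\ell_k\le N$. Lemma \ref{L:K}(iv) gives
\[
\gamma_N^*\lesssim\sum_k\xi_k\min\Big(1,\frac{\ell_k}N\Big)+\inf_{\lambda\ge0}\Big(\lambda M+\frac1N\sum_{b_Q>\lambda w_Q}b_Q\nu_Q\Big).
\]
By Minkowski's inequality, the first term has $\ell^2$-norm in $N$ at most a constant times $\sum\xi_k\ell_k^{1/2}=M$. For the second, give each $Q\in\cD$ the mass $w_Q\nu_Q/M$ and put $g(Q)=b_Q/w_Q$. By \eqref{e:nu}, $\|g\|_2\lesssim1$. Let $g^*$ be the decreasing rearrangement of $g$. The choice $\lambda=g^*(N)$ bounds the second term by $\frac{2M}N\int_0^Ng^*$. By Hardy's inequality its $\ell^2$-norm is also $\lesssim M$. Hence $\|W\|_{1,2}=\|\gamma^*\|_2\lesssim M$.
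\end{proof}

\section{\bf Lipschitz functions in arbitrary ideals}\label{S:5}

We begin with the upper estimate for a general compact perturbation.

\begin{proposition}\label{P:upper}
Let $A,B$ be selfadjoint with spectra in $[0,1]$, let $A-B$ be compact with $\xi=s(A-B)$, and let $\|f\|_{\Lip}\le1$. There is a damping $\theta$ for $\xi$ such that
\[
s_{3\cdot2^j}\big(f(A)-f(B)\big)\lesssim2^{-j}\sum_{k\le2^j}\theta_{kj}\xi_k+(\xi_c)_{2^j}\qquad(j\ge0).
\]
\end{proposition}
\begin{proof}
We keep the notation \eqref{e:Ap}. The operator $W$ is compact, by polynomial approximation of $f$. We first show that
\begin{equation}\label{e:tail}
s_n(W-W_p)\lesssim(\xi_c)_n\qquad\text{for }p\ge n.
\end{equation}
Let $L\ge0$ and $\delta=4^{-L}$. Let $A',B'$ be obtained from $A,A_p$ by applying the function $\delta\lfloor x/\delta\rfloor$. Each has at most $4/\delta$ points in its spectrum, and $s_i(A'-B')\le\xi_{n+i}+2\delta$. Also $f(A')-f(B')$ is within $2\delta$ of $W-W_p$ in norm.

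Choose a contraction $U$ of rank at most $n$ with $\tr((W-W_p)U)\ge ns_n(W-W_p)$, and put $Z=T_{f^{[1]}}^{B',A'}(U)$. Expanding in the finitely many spectral projections shows that
\[
\tr\big((f(A')-f(B'))U\big)=\tr\big((A'-B')Z\big),\qquad\rank Z\le4n/\delta=2^{2L+2}n.
\]
Moreover, $\sum_{i\le n}s_i(Z)\le\sqrt n\,\|Z\|_2\le n$, and $s_i(Z)\lesssim n/i$ by \eqref{e:weak}. Therefore
\begin{align*}
s_n(W-W_p)&\le2\delta+\frac1n\sum_i(\xi_{n+i}+2\delta)s_i(Z)\\
&\lesssim\sum_{j<2L+2}\xi_{2^jn}+(L+1)4^{-L}\lesssim\xi_n+\sum_{j<L}\xi_{2^jn}+2^{-L}.
\end{align*}
Now \eqref{e:inf} gives \eqref{e:tail}.

For arbitrary $p\ge0$ and $n$, let $p'=\max(p,n)$ and write $W=W_p+(W_{p'}-W_p)+(W-W_{p'})$. By \eqref{e:weak} and \eqref{e:tail},
\[
s_{3n}(W)\le s_n(W_p)+\frac Cn\sum_{p<k\le n}\xi_k+C(\xi_c)_n.
\]
By Theorem \ref{T:endpoint} with $r=3$, we may take the absolute constant $C$ so large that also $\|W_p\|_{1,2}\le CM_p$. Then $\gamma_j=2^j\big(C^{-1}s_{3\cdot2^j}(W)-(\xi_c)_{2^j}\big)_+$ satisfies the hypothesis of Proposition \ref{P:test}(ii).
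\end{proof}

Next we show that every damping occurs. The building block lets a rank one perturbation distribute its allowance in a prescribed way.

\begin{example}\label{E:rankone}
There is an integer $K$ with the following property. Let $i\ge0$ be an integer, and let $\beta_t\in[0,1]$, $t\ge0$, satisfy $\sum\beta_t^2\le i+3$. Then there are a set $E\subset[0,1]$ with $|E|\ge2^{-i/2}$ and a function $f$ with $f(0)=0$, $\|f\|_{\Lip}\lesssim1$, such that the operator $W$ with kernel $f^{[1]}$ on $L^2(E)$ satisfies
\[
s_{K^{t+1}}(W)\gtrsim\beta_t|E|K^{-t}\qquad(t\ge0).
\]
\end{example}
\begin{proof}[Construction]
First replace $\beta_t$ by $\sup_s2^{-|s-t|}\beta_s$, which at most doubles $\sum\beta_t^2$. Call $t$ a \emph{reset} if it is the first index at which the partial sums of $\beta^2$ reach some positive multiple of $10$. There are at most $\lfloor(i+3)/5\rfloor\le i/2$ resets. Now replace $\beta_t$ by the maximum of $\beta_t$ and of the numbers $2^{-|t-s|}$ with $s$ a reset. Then $\beta_t=1$ at the resets, consecutive terms of $\beta$ differ by a factor of at most $2$, and the sum of $\beta_t^2$ over any interval without resets is $\lesssim1$.

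Let $K\ge16$ be a multiple of $8$, and let $\Lambda(x)=\min(x,1-x)$. We construct families $\cF_t$ of $K^t$ intervals of equal length, and functions $f_t$ affine on each of them. Start with $\cF_0=\{[0,1]\}$ and $f_0(x)=x$. Let $Q\in\cF_t$, and let $m$ be the slope of $f_t$ on $Q$. If $t$ is not a reset, put $Q^\circ=Q$. If $t$ is a reset, let $Q^\circ$ be the left half of $Q$, change the slope to $1$ on $Q^\circ$ and to $2m-1$ on the right half, and then put $m=1$. In either case, obtain $f_{t+1}$ by adding on $Q^\circ$ the tent $\mathrm i\beta_tm|Q^\circ|\Lambda$, with $\Lambda$ transplanted to $Q^\circ$. The $K$ equal parts of $Q^\circ$ go into $\cF_{t+1}$. The slopes on them are $m(1\pm\mathrm i\beta_t)$.

The slopes on members of $\cF_t$ thus have modulus $\prod(1+\beta_s^2)^{1/2}$, the product being taken since the last reset. This lies between $1$ and an absolute constant. Hence $\|f_t\|_{\Lip}\lesssim1$ and $\|f_{t+1}-f_t\|_{\Lip}\lesssim\beta_t$. The function $f_{t+1}-f_t$ vanishes off the interiors of the members of $\cF_t$. Let $f=\lim f_t$ and $E=\bigcap_t\bigcup\cF_t$. Each reset halves the measure, so $|E|\ge2^{-i/2}$.

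Fix $t$, and put $N=K^t$, $L=|Q^\circ|$ and $\sigma=|E|K^{-t-1}$. Summing geometric series gives
\[
|f-f_t|\lesssim\beta_tL,\qquad|f-f_{t+1}|\lesssim\beta_tL/K,
\]
with constants independent of $K$. For $Q\in\cF_t$, let $X_1,X_2,Y_1,Y_2$ be the intersections of $E$ with the members of $\cF_{t+1}$ that begin at the relative positions $\frac14,\frac12,\frac38,\frac34$ of $Q^\circ$. Each has measure $\sigma$. The functions
\[
u_Q=(1_{X_1}-1_{X_2})/\sqrt{2\sigma},\qquad v_Q=(1_{Y_1}-1_{Y_2})/\sqrt{2\sigma}
\]
form two orthonormal systems. Let $\Gamma$ be the $N\times N$ matrix $(\langle Wv_{Q'},u_Q\rangle)$. Its $(Q,Q')$ entry is $\sigma/2$ times the average of
\[
\square f=f^{[1]}(x_1,y_1)-f^{[1]}(x_2,y_1)-f^{[1]}(x_1,y_2)+f^{[1]}(x_2,y_2)
\]
over $x_r\in X_r(Q)$ and $y_r\in Y_r(Q')$. Notice that $\square$ annihilates affine functions.

At the points $\frac14,\frac12,\frac38,\frac34$ we have $\square\Lambda=-1$. So for $Q=Q'$ we get $\square f=-\mathrm i\beta_tm(1+O(1/K))$. Fix $K$ so large that this error is at most $\frac12$. Then $\|\Gamma\|_1\ge\sigma\beta_tN/4$.

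Now let $Q\ne Q'$ be $d$ places apart in $\cF_t$, with smallest common ancestor in $\cF_{t-r}$. On that ancestor $f_{t-r}$ is affine, and $g=f-f_{t-r}$ satisfies $|g(x)-g(y)|\lesssim2^r\beta_t(|x-y|+L)$. All the differences between an $x_1$ or $x_2$ and a $y_1$ or $y_2$ are comparable in modulus to a number $D\gtrsim dL$. Subtract the constant $g(x_1)$ from $g$, and take second differences of $g(x)/(x-y)$ and $g(y)/(x-y)$ separately. This gives
\[
|\square f|=|\square g|\lesssim2^r\beta_t\Big(L\cdot\frac L{D^2}+D\cdot\frac{L^2}{D^3}\Big)\lesssim2^r\beta_td^{-2}.
\]
The intervals $Q,Q'$ lie in different members of $\cF_{t-r+1}$, so there are at most $2dNK^{1-r}$ pairs with given $d$ and $r$. Summing over $d$ and $r$ gives $\|\Gamma\|_2^2\lesssim\sigma^2\beta_t^2N$.

Since $\|\Gamma\|_1\le\sqrt{n-1}\,\|\Gamma\|_2+Ns_n(\Gamma)$, there is an absolute $c>0$ with
\[
s_{\lceil cN\rceil}(W)\ge s_{\lceil cN\rceil}(\Gamma)\gtrsim\sigma\beta_t.
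\]
Apply this with $t+t_0$ in place of $t$, where $cK^{t_0}\ge K$.
\end{proof}

\begin{proposition}\label{P:Id}
$I_d\subset I_{\Lip}$ for every ideal $I$.
\end{proposition}
\begin{proof}
Let $\xi\in\Sigma(I)$ with $\xi_1\le1$, let $\theta$ be a damping, and put $\tau_j=2^{-j}\sum_{k\le2^j}\theta_{kj}\xi_k$. Let $n_i$ be the number of $k$ with $2^{-i-1}<\xi_k\le2^{-i}$. When $n_i>0$, let $\bar\theta_{ij}$ be the mean of $\theta_{kj}$ over these $k$. By convexity, $\sum_j\bar\theta_{ij}^2\le i+2$. For the $j$ with $0<\tau_j\le2^{1-i}$ put $r_{ij}=2^{-i}\bar\theta_{ij}/\tau_j$. Apply Example \ref{E:rankone} with
\[
\beta_0=1,\qquad\beta_t=\sup\{\bar\theta_{ij}\mid K^t\le r_{ij}<K^{t+1}\}\quad(t\ge1),
\]
where $\sup\emptyset=0$.

Rescale the resulting set and function to the interval $2^{-i/2}[10,11]$, keeping the slopes. We obtain a set $E_i$ with $|E_i|\ge2^{-i}$ and a function of modulus $\lesssim2^{-i/2}$. The gaps between these intervals are comparable to their lengths, so the functions have a common Lipschitz extension $f$.

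On $L^2(E_i)$ let $G_i$ be multiplication by $x$, and let $X_i$ have the principal value kernel $2^{-i}/(\pi|E_i|(x-y))$. As a multiple of a compression of the Hilbert transform, $X_i$ is a skew-adjoint contraction. The commutator $[G_i,X_i]$ has rank one and norm $2^{-i}/\pi$, and
\[
s_{K^{t+1}}([f(G_i),X_i])\gtrsim\beta_t2^{-i}K^{-t}.
\]
It follows that $[f(G_i),X_i]$ has at least $r_{ij}$ s-numbers $\gtrsim\tau_j$. For $r_{ij}<K$ this uses $t=0$ and $\tau_j\le2^{1-i}$. Otherwise it uses the $t$ with $K^t\le r_{ij}<K^{t+1}$.

Let $G$ and $X$ be the direct sums over $i$ of $n_i$ copies of $G_i$ and $X_i$. Then $s([G,X])\le\xi$. If $\tau_j>0$, the number of s-numbers of $[f(G),X]$ that are $\gtrsim\tau_j$ is at least
\[
\sum_{i:\,2^{1-i}\ge\tau_j}n_ir_{ij}\ge\frac1{\tau_j}\sum_{k\le2^j,\ \xi_k\ge\tau_j/2}\theta_{kj}\xi_k\ge2^{j-1}.
\]
Hence $\xi_\theta\lesssim D_2s([f(G),X])$, and Lemma \ref{L:cayley} applies.
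\end{proof}

The capped tails come from a single function on a Cantor set.

\begin{example}\label{E:tree}
There is a Lipschitz function $f$ with the following property. For all $c_1\ge\dots\ge c_L>0$ there are matrices $0\le G\le1$ and $X=-X^*$ such that

\textup{(i)} $\|X\|\le\frac54\sum6^kc_k$;

\textup{(ii)} $s([G,X])$ is dominated by the list in which each $2c_k$ is repeated $2^k$ times;

\textup{(iii)} for $0\le j<L$ we have $[f(G),X]=W'+W''$ with $s_{2^j}(W')\ge\frac23\sum_{k>j}c_k$ and $\|W''\|_1\le\frac32\sum_{k\le j}2^kc_k$.
\end{example}
\begin{proof}[Construction]
For finitely supported sequences $x$ of zeros and ones put $g(x)=\sum x_k6^{-k}$ and $f(g(x))=\sum x_k(-6)^{-k}$. If $x$ and $y$ first differ at the place $k$, then $|g(x)-g(y)|\ge\frac456^{-k}$ and
\begin{equation}\label{e:ratio}
f^{[1]}(g(x),g(y))=(-1)^k\frac{1+u_-}{1+u_+},\qquad u_\pm=\sum_{r>k}(\pm6)^{k-r}\frac{x_r-y_r}{x_k-y_k}.
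\end{equation}
Since $|u_\pm|\le\frac15$, the fraction lies in $[\frac23,\frac32]$. In particular $f$ has a Lipschitz extension to $\mathbb R$.

On $\ell^2(\{0,1\}^L)$ let $G$ be multiplication by $g$. Let $P_k$ be the projection onto the functions of the first $k$ coordinates, and put $U_k=2P_{k-1}-P_k$. The entry $U_k(x,y)$ is $2^{k-L}$ if $x,y$ first differ at $k$, and $0$ otherwise. So $U_k$ has row sums $1$. Put $Y=\sum(-1)^kc_kU_k$ and $X(x,y)=Y(x,y)/(g(x)-g(y))$, with zeros on the diagonal. Then $X=-X^*$ and $[G,X]=Y$. Schur's test gives (i).

On the range of $P_k-P_{k-1}$, which has dimension $2^{k-1}$, the operator $Y$ is the scalar $-(-1)^kc_k+\sum_{r>k}(-1)^rc_r$, of modulus at most $2c_k$. On the constants it has modulus at most $c_1$. This gives (ii).

For (iii), let $W'$ and $W''$ be the parts of $[f(G),X]$ that come from $k>j$ and $k\le j$. By \eqref{e:ratio}, $W'$ is the direct sum of $2^j$ nonnegative matrices with row sums at least $\frac23\sum_{k>j}c_k$. The $k$th term of $W''$ consists of $2^k$ blocks. Each is the Schur product of $(1+u_-)/(1+u_+)$ with a constant matrix of trace norm $c_k$. On a block, $u_\pm$ has the form $a(x)-b(y)$ with $|a|,|b|\le\frac1{10}$, as one sees by writing $x_r-y_r=(x_r-\frac12)-(y_r-\frac12)$. Expanding in a geometric series, we see that the Schur product increases the trace norm by a factor of at most $\frac65\cdot\frac54=\frac32$.
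\end{proof}

\begin{theorem}\label{T:main}
$I_{\Lip}=I_d+I_c$ for every ideal $I$.
\end{theorem}
\begin{proof}
After scaling, Proposition \ref{P:upper} gives $I_{\Lip}\subset I_d+I_c$. In view of Proposition \ref{P:Id}, it remains to show that $\xi_c\in\Sigma(I_{\Lip})$ for $\xi\in\Sigma(I)$ with $\xi_1\le1$.

Put $x_m=\xi_{2^m}$. If $x_m=0$, then $(\xi_c)_{2^m}=0$. If $x_m>0$, let $r_m$ be the least positive integer with $36^{-r_m}\le x_m$. Then $r_m$ is nondecreasing, $36^{r_m}x_m\le36$, $r_m\le\log(e/x_m)$, and
\begin{equation}\label{e:cap}
(\xi_c)_{2^m}\le\sum_{j<6r_m}x_{m+j}+2^{1-6r_m}\le8\sum_{j<r_m}x_{m+j}.
\end{equation}
Divide $\{m\ge0\mid x_m>0\}$ into consecutive intervals $J_1,J_2,\dots$, where $J_i$ begins at $p_i$ and has $r_{p_i}$ elements. If there is a last interval it may be shorter, and we take the next one to be empty. For each $i$ take $2^{p_i}$ copies of Example \ref{E:tree}, with $c_1,c_2,\dots$ the numbers $x_m$, $m\in J_i\cup J_{i+1}$. Let $G$ and $X$ be the direct sums of all these matrices.

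By (i), the $i$th summand of $X$ has norm $\lesssim x_{p_i}6^{r_{p_i}}+x_{p_{i+1}}6^{r_{p_i}+r_{p_{i+1}}}\lesssim1$, the second term being absent if $J_{i+1}$ is empty. So $X$ is bounded. Each $m$ is used for at most two values of $i$, so (ii) gives $s([G,X])\le2D_8\xi$. Hence $W=[f(G),X]\in I_{\Lip}$ by Lemma \ref{L:cayley}.

Let $1\le m\in J_i$. Every index $l$ with $m\le l<m+r_m$ and $x_l>0$ lies in $J_i\cup J_{i+1}$. So (iii) with $j=m-p_i$, applied to the $2^{p_i}$ copies, and \eqref{e:cap} give
\[
(\xi_c)_{2^m}\lesssim s_{2^{m-1}}(W)+2^{-m}\sum_{p_i\le l<m}2^lx_l.
\]
In the last sum $m-l<r_{p_i}\le r_l$. For $k\ge1$ and $l=\lceil\log_2k\rceil$ put $\eta_k=x_l$, and put $\theta_{kj}=1$ for $0\le j-l<r_l$ and $\theta_{kj}=0$ otherwise. Then $\eta\le\xi$, $\theta$ is a damping for $\eta$, and the last term above is at most $2(\eta_\theta)_{2^m}$. Since $\eta_\theta\in\Sigma(I_{\Lip})$ by Proposition \ref{P:Id}, we conclude that $\xi_c\in\Sigma(I_{\Lip})$.
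\end{proof}

We now return to questions (i) and (iii) of the introduction.

\begin{corollary}\label{C:small}
$I_{\Lip}\supset\cL_{1,2}$ for every ideal $I$. Equality holds if and only if $\sum\xi_k(\log(e/\xi_k))^{1/2}<\infty$ for all $\xi\in\Sigma(I)$ with $\xi_1\le1$. In particular, $F_{\Lip}=(\cL_p)_{\Lip}=\cL_{1,2}$ for $0<p<1$.
\end{corollary}
\begin{proof}
If $\eta\in\Sigma(\cL_{1,2})$, then $\theta_{1j}=c\,2^j\eta_{2^j}$ is a damping for $\langle1,0,0,\dots\rangle$ when $c>0$ is small. So $\cL_{1,2}\subset F_d\subset I_{\Lip}$. The condition is sufficient for equality by Theorem \ref{T:endpoint}.

If it fails for $\xi$, choose disjoint finite sets $B_1,B_2,\dots$ with $\sum_{k\in B_i}\xi_k\ell_k^{1/2}\ge1$. Choose disjoint finite sets $J_i$ with $|J_i|\ge\ell_k$ and $2^j\ge k$ for all $k\in B_i$, $j\in J_i$. Put $\theta_{kj}=(\ell_k/|J_i|)^{1/2}$ on $B_i\times J_i$ and $\theta_{kj}=0$ elsewhere. Then $\sum_{j\in J_i}(2^j(\xi_\theta)_{2^j})^2\ge1$ for every $i$, so $\xi_\theta\notin\Sigma(\cL_{1,2})$.
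\end{proof}

\begin{corollary}\label{C:trace}
\textup{(i)} $(\cL_1)_{\Lip}=(\cL_1)_d$.

\textup{(ii)} Every $\eta\in\Sigma((\cL_1)_{\Lip})$ satisfies $n\eta_n\to0$ and $\sum\eta_n/\log(n+1)<\infty$.

\textup{(iii)} If $\eta\in\co$, $n\eta_n$ is nonincreasing and $\sum\eta_n/\log(n+1)<\infty$, then $\eta\in\Sigma((\cL_1)_{\Lip})$.
\end{corollary}
\begin{proof}
(i) We have $\sum_n(\xi_c)_n\le\sum_j\sum_n\xi_{2^jn}\le2\sum\xi_k$. So $(\cL_1)_c\subset\cL_1\subset\cL_{1,2}\subset F_d$.

(ii) It suffices to consider $\eta=s(W)$ with $W$ as in Proposition \ref{P:upper} and $\xi$ summable. Since $\xi_c$ is summable, it is enough to show that $\gamma_j=\sum_{k\le2^j}\theta_{kj}\xi_k$ tends to zero and that $\sum\gamma_j/(j+1)<\infty$. The first follows by dominated convergence. By the Cauchy--Schwarz inequality,
\[
\sum_j\frac{\gamma_j}{j+1}\lesssim\sum_k\xi_k\Big(\frac{\ell_k}{\log(ek)}\Big)^{1/2}.
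\]
This is finite, as one sees by separating the terms with $\xi_k\ge k^{-2}$ from the others.

(iii) Assume that $\eta_1\le1$ and put $\xi_k=\eta_k/\log(ek)$. Then $\xi$ is summable and $\ell_k\ge\log(ek)$. So $\theta_{kj}=\frac12$ for $k\le2^j\le k^2$, and $\theta_{kj}=0$ otherwise, defines a damping. We have
\[
2^j(\xi_\theta)_{2^j}\ge2^{j-1}\eta_{2^j}\sum_{2^{j/2}\le k\le2^j}\frac1{k\log(ek)}\gtrsim2^j\eta_{2^j}.\qedhere
\]
\end{proof}

Thus $F_{\Lip}\subsetneq(\cL_1)_{\Lip}\subsetneq\cL_{1,\infty}$, and $(\cL_1)_{\Lip}$ does not even contain all the operators with $s_n=o(1/n)$.

\begin{corollary}\label{C:stable}
\textup{(i)} $I_{\Lip}=I$ if and only if $I=I_a=I_c$.

\textup{(ii)} A principal ideal $(\xi)$ has this property if and only if $\xi_a=O(\xi)$ and there is an $m$ with $\xi_{mn}\le\frac12\xi_n$ for all large $n$.
\end{corollary}
\begin{proof}
(i) Each of $I_{\Lip}$, $I_a$ and $I_c$ contains $I$. By Proposition \ref{P:three}, $I_d\subset I$ if and only if $I_a\subset I$. Now apply Theorem \ref{T:main}.

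(ii) Normalize $\xi_1=1$. The equality $(\xi)_a=(\xi)$ means that $\xi_a=O(\xi)$, and then $\Sigma((\xi))$ consists of the sequences that are $O(\xi)$ (see \cite[\S\S2, 3]{KW1}). In that case $(\xi)_c=(\xi)$ means that $\xi_c\le C\xi$ for some $C$. The stated condition implies this, by summing a geometric series. Conversely, if $\xi_c\le C\xi$ and $L\ge2C$ is an integer, then $L\xi_{2^Ln}\le(\xi_c)_n\le C\xi_n$ as soon as $\xi_n\le2^{-L}$.
\end{proof}

By (i) and \cite[Theorem 5.6]{DFWW}, an ideal that supports a nonzero trace is never preserved by all Lipschitz functions. On the other hand, $\xi_c\lesssim\xi\log(e/\xi)$. So the ideal generated by all the sequences $\langle(\log\log n)^p/\log n\rangle$, $p\in\mathbb N$, is preserved, although the Calder\'on operator diverges on each of its generators.

We do not know the analog of Theorem \ref{T:main} for a fixed function $f$, nor for perturbations of commuting tuples of selfadjoint operators.

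\end{document}
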